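\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mer}{\mathcal M}
\newcommand{\ia}{\mathfrak a}
\newcommand{\ic}{\mathfrak c}

\title{Desingularization of positive currents on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study how far the singularities of a closed positive $(1,1)$-current on a complex threefold can be resolved by blowing up points and smooth curves. A complete resolution is impossible in general. It turns out that, for every $\varepsilon>0$, finitely many blow-ups make the pull-back of the current the sum of a divisor with simple normal crossings and a positive current whose Lelong numbers are all smaller than $\varepsilon$. This answers in dimension three a question of Favre, Guedj and Jonsson, who proved the corresponding statement for surfaces. The main step lowers the maximal Lelong number by a fixed factor. It is governed by a Legendre transform of the current in a generic direction.
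\end{abstract}
\maketitle

\section{Introduction}
Recall that the {\em Lelong number} $\nu(T,x)$ of a closed positive $(1,1)$-current $T$ is the analytic version of multiplicity. If $T$ is the current of integration over a divisor, then $\nu(T,x)$ is the multiplicity of this divisor at $x$. Hironaka's theorem says that after finitely many blow-ups the divisor has simple normal crossings.

What is left of this theorem for an arbitrary current? Its Lelong numbers may be positive on a dense set, and even the current with potential $\log(|x_1|+|x_2|^{\sqrt2})$ cannot be resolved in finitely many steps. One may still hope to resolve $T$ up to a small error. This means finding, for a given $\varepsilon>0$, a composition $\pi:Y\to X$ of blow-ups with smooth centres such that
\begin{equation}\label{eq-main}
\pi^*T=[D]+R,\qquad \nu(R,y)<\varepsilon\ \text{ for all } y\in Y,
\end{equation}
where $D$ is an effective $\R$-divisor with simple normal crossing support and $R$ is a closed positive current. This is possible on surfaces, and Favre, Guedj and Jonsson asked whether it is possible in dimension $n\ge3$, see \cite[Question 34]{DGZ}. Theorem \ref{thm-main} gives the affirmative answer for $n=3$. It holds on every compact complex threefold, and near every compact subset of an arbitrary threefold, in particular for germs.

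It is instructive to compare the two dimensions. On a surface we only blow up points, and this never increases the Lelong numbers. On a threefold we also have to blow up curves, and this can increase them without bound, see Example \ref{ex-growth}. Furthermore, Lelong numbers are real, so a procedure that merely decreases them need not bring them close to zero. We show in Theorem \ref{thm-round} that their maximum can always be lowered by a {\em fixed factor}. To do so we project a germ of the threefold to a plane and take a Legendre transform of $T$ along the fibres. The result is a one-parameter family of plane singularities, and all its members can be made small at once. After this preparation it suffices to blow up the curves with large Lelong numbers in decreasing order, and then finitely many points.

Part I collects the valuative tools and treats families in the plane. Part II lowers the maximal Lelong number. Part III shows that normal crossings can be restored at a controlled cost, and deduces the main theorem.

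The behaviour of currents under sequences of blow-ups was first studied by Mimouni, see \cite{BlM}. The decomposition \eqref{eq-main} was obtained by Guedj \cite{Gu} for compact surfaces, and by Favre and Jonsson \cite{FJ} for germs of surfaces. Proposition \ref{prop-plane} is a version of their theorem with a parameter. We are not aware of a published answer in any dimension $n\ge3$. We pass from currents to functions by Demailly's approximation \cite{De}, in the valuative form of \cite{FJ,BFJ}. Projecting along a generic direction goes back to Jung, and Lemma \ref{lem-match} is in the spirit of Kiselman's minimum principle \cite{Ki} and of Villamayor's elimination algebras \cite{Vi}. Part III follows the usual scheme of resolution by maximal contact \cite{BM,Wl,Ko}, to which we add an estimate for the Lelong numbers.

The question remains open for $n\ge4$. Remark \ref{rem-higher} indicates where the dimension is used.

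\ \\

\noindent{\bf\Large Part I. Currents and valuations.}
\section{Lelong numbers under blow-ups}
Let $X$ be a complex manifold of dimension three and $K\subset X$ a compact set. We shrink $X$ around $K$ whenever convenient, and on a modification of $X$ we only consider the points over $K$. A {\em current} is a closed positive $(1,1)$-current. A {\em blow-up} has a point or a smooth curve as its centre, and a {\em model} is the result of finitely many blow-ups.

For an irreducible analytic set $Z$ we write $\nu(T,Z)=\inf_{x\in Z}\nu(T,x)$. By Siu's theorem \cite{Si}, the sets $\{\nu(T,\cdot)\ge c\}$, $c>0$, are closed and analytic, and $T-\nu(T,Z)[Z]$ is positive if $Z$ is a surface. The {\em strict transform} $T'$ of $T$ on a model $\pi:Y\to X$ is the current $\pi^*T-\sum\nu(\pi^*T,G)[G]$, where $G$ runs over the exceptional prime divisors. It is additive in $T$.

A {\em valuation over} $p\in X$ is $v=c\ord_G$, where $c>0$ and $G$ is a prime divisor, meeting the fibre over $p$, on a modification $\pi$ of a neighbourhood of $p$. We set $v(T)=c\,\nu(\pi^*T,G)$. The {\em log discrepancy} of $v$ is $A(v)=c(1+\ord_G\operatorname{Jac}\pi)$. For a point or a curve $Z$ of a model, $\ord_Z$ is the valuation given by its blow-up. If the exceptional divisors $G_i$ containing $Z$ are smooth, then
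\begin{equation}\label{eq-strict}
\nu(T',Z)=\ord_Z(T)-\sum\ord_{G_i}(T).
\end{equation}

\begin{lemma}\label{lem-approx}
There are holomorphic germs $f_m$ at $p$, $m\ge1$, such that $\ord_pf_m\le m\,\nu(T,p)$ and
$$|v(T)-v(f_m)/m|\le A(v)/m$$
for all valuations $v$ over $p$.
\end{lemma}
\begin{proof}
Let $\varphi$ be a local potential of $T$, and let $g_1,\dots,g_l$ generate the ideal $J$ of germs $g$ with $|g|^2e^{-2m\varphi}$ integrable. Demailly's theorem \cite[Proposition 3.1]{De} gives $m\varphi\le\log\sum|g_i|+O(1)$ near $p$. Thus $v(J)\le m\,v(T)$. Integrability at a general point of $G$ gives $v(J)\ge m\,v(T)-A(v)$.

Take for $f_m$ a general linear combination of the $g_i$. Then $\ord_pf_m=\ord_pJ$. By Bertini's theorem, on a log resolution of $J$ the divisor of $f_m$ is the divisor of $J$ plus a smooth hypersurface. The value of $v$ on a smooth hypersurface is at most the log discrepancy of $v$ over this resolution, hence at most $A(v)$. Thus $0\le v(f_m)-v(J)\le A(v)$.
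\end{proof}

Consequently, a homogeneous linear inequality between finitely many valuations holds for currents once it holds for functions.

\begin{corollary}\label{cor-double}
If $x'$ is a point over $x\in Z$ on the blow-up of $Z$, then
$$\nu(T',x')\le2\nu(T,x)-\nu(T,Z).$$
In particular, blowing up a point does not increase Lelong numbers.
\end{corollary}
\begin{proof}
Choose coordinates in which $Z$ is a coordinate subspace and $x'$ is the origin of a standard chart. Let $f$ have order $k$ at $x$ and order $l$ along $Z$. A monomial of $f$ of degree $k$ gives a monomial of its strict transform of degree at most $2k-l$, and distinct monomials remain distinct.
\end{proof}

\begin{example}\label{ex-growth}
The potential $\log(|y|+|x_2|^N)$ has Lelong numbers at most $1$. Blow up the curve $\{x_1=y=0\}$, and then repeatedly the curve cut out by the last exceptional divisor on the strict transform of $\{y=0\}$. After $k$ steps we get the potential $\log(|x_1^kz|+|x_2|^N)$. Its Lelong number at the origin is $\min(k+1,N)$.
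\end{example}

\section{Families of singularities in the plane}
Let $(S,o)=(\C^2,0)$. A {\em prime} $E$ over $o$ is either an exceptional curve of a sequence of point blow-ups over $o$, or a branch of an analytic curve through $o$. We denote its log discrepancy by $A(E)$. Recall that $\ord_E\ia\le\ord_o(\ia)A(E)$ for any non-zero ideal $\ia\subset\mathcal O_{S,o}$.

\begin{definition}
A real function $\psi$ on the primes is {\em tame} if for every $\epsilon>0$ there are a non-zero ideal $\ia$ and $c>0$ with $|\psi(E)-c\ord_E\ia|\le\epsilon A(E)$ for all $E$. A {\em tame family} consists of tame functions $\psi_t$, indexed by a compact interval, such that $|\psi_t(E)-\psi_{t'}(E)|\le C|t-t'|A(E)$ for a constant $C$.
\end{definition}

A {\em frame} $(B,\Delta)$ consists of a sequence $B\to S$ of point blow-ups over $o$ and a simple normal crossing curve $\Delta\subset B$ containing the exceptional locus. We {\em refine} a frame by blowing up points, replacing $\Delta$ by its total transform, and by adding components to $\Delta$. For $b\in B$ over $o$, let $E_b$ be the exceptional curve of the blow-up of $b$. The {\em excess} of $\psi$ at $b$ is
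$$\rho(b)=\psi(E_b)-\sum_{E_i\ni b}\psi(E_i),$$
where the sum is over the components of $\Delta$ through $b$.

\begin{proposition}\label{prop-plane}
For a tame family $\psi_t$ and $\delta>0$ there is a frame on which, as well as on all its refinements, every $\psi_t$ has excess at most $\delta$ at all points over $o$.
\end{proposition}
\begin{proof}
For the order of an ideal, $\rho(b)$ is the multiplicity at $b$ of a general element of this ideal, after the components of $\Delta$ are removed from its divisor. So the excess is non-negative and does not grow when components are added. It also satisfies the proximity inequality
\begin{equation}\label{eq-prox}
\rho(b_1)+\dots+\rho(b_l)\le\rho(b)
\end{equation}
for distinct points $b_j$ lying on $E_b$ or on its strict transforms. These properties pass to tame functions. In particular, refinement does not increase the excess. Also, a given exceptional curve and its strict transforms carry only finitely many points of excess at least $\delta$.

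Consider first a single tame function $\psi$. Choose $\ia$ and $c$ for $\epsilon=\delta/3$, and set $\chi=\psi-c\ord\ia$. Start from a frame with $B\ne S$ on which $\ia$ is the ideal of a divisor supported in $\Delta$. Here, and on all refinements, $\chi$ and $\psi$ have the same excess. Blow up the points of excess at least $\delta$ as long as there are any.

If this process is infinite, then K\"onig's lemma gives an infinite chain of such points with $b_{k+1}\in E_{b_k}$. The numbers $\rho(b_k)$ decrease to a positive limit. By \eqref{eq-prox}, for large $k$ the point $b_{k+2}$ is not on the strict transform of $E_{b_k}$. The chain also leaves every fixed exceptional curve. Hence for large $k$ the only exceptional curve through $b_{k+1}$ is $E_{b_k}$, and so $A(E_{b_k})=k+O(1)$. At most one branch $\Gamma\subset\Delta$ passes through $b_{k+1}$, and $|\chi(\Gamma)|\le\epsilon$. Thus
$$\chi(E_{b_{k+1}})\ge\chi(E_{b_k})+\delta-\epsilon=\chi(E_{b_k})+2\epsilon.$$
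This contradicts $\chi\le\epsilon A$.

Now take for each $t$ a frame on which $\psi_t$ has excess less than $\delta/2$. On a fixed frame $A(E_b)$ is bounded, so $\psi_{t'}$ has excess at most $\delta$ there for all $t'$ close to $t$. Finitely many of these neighbourhoods cover the interval, and we take a common refinement of the corresponding frames.
\end{proof}

By refining further, we may always assume that $B\ne S$, that $\Delta$ contains the strict transform of any given curve, and that the non-exceptional components of $\Delta$ are pairwise disjoint.

\section{Discs}\label{sec-discs}
Choose coordinates $(x_1,x_2,y)$ at $p$ so that the $y$-axis is not contained in the tangent cone of any of the countably many surfaces $\{f_m=0\}$. Any given smooth surface through $p$ can serve as $\{y=0\}$. We project to the plane $S$ with coordinates $x_1,x_2$. By the Weierstrass preparation theorem we may assume that
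\begin{equation}\label{eq-weier}
f_m=y^d+c_1y^{d-1}+\dots+c_d,\qquad \ord_oc_j\ge j,\qquad d\le m\,\nu(T,p).
\end{equation}

Let $\mer$ be the field of meromorphic germs on $(S,o)$. Take a prime $E$, an element $\xi\in\mer$ with $\ord_E\xi\ge0$, and a rational number $r\ge0$. The {\em disc} over $E$ with centre $\xi$ and {\em depth} $r$ is the valuation
$$v_{E,\xi,r}\Big(\sum g_j(y-\xi)^j\Big)=\min_j(\ord_Eg_j+jr).$$
Either it vanishes on all $f_m$, or it is a valuation over $p$ with log discrepancy $A(E)+r$. In both cases the limit $\phi(v)=\lim v(f_m)/m$ exists, and
\begin{equation}\label{eq-disc}
|\phi(v)-v(f_m)/m|\le(A(E)+r)/m.
\end{equation}
We have $\phi(v)=v(T)$ for valuations over $p$. By \eqref{eq-weier}, the function $r\mapsto\phi(v_{E,\xi,r})$ vanishes at $0$, is concave, and has slopes in $[0,\nu(T,p)]$.

\ \\

\noindent{\bf\Large Part II. Lowering the Lelong numbers.}
\section{The Legendre transform}
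Until Theorem \ref{thm-round} we fix $p$. We assume that $\nu(T,p)\le1$, and that $\nu(T,Z)\le1/2$ for all surfaces $Z$ through $p$. Define
$$\psi_t(E)=\sup_{\xi,r}\big(\phi(v_{E,\xi,r})-tr\big).$$

\begin{lemma}\label{lem-match}
Let $m\ge10$, and let $k\ge0.6m$ be an integer. Then
$$\Psi_{m,k}(E)=\sup_{\xi,r}\big(v_{E,\xi,r}(f_m)-kr\big)$$
is a positive multiple of $\ord_E\ia$ for a non-zero ideal $\ia$ independent of $E$.
\end{lemma}
\begin{proof}
If $d\le k$ then $\Psi_{m,k}=0$, so assume $k<d$. Note that $2k>d$. By Lemma \ref{lem-approx}, the roots $y_1,\dots,y_d$ of $f_m$ have multiplicities at most $m/2+1\le k$. Extend $u=\ord_E$ to an algebraic closure of $\mer$. Then $u(y_i)\ge0$ and
$$v_{E,\xi,r}(f_m)=\sum_i\min(r,u(y_i-\xi)).$$
For a collection $P$ of $d-k$ disjoint ordered pairs of indices, put $\Pi_P=\prod_{(i,j)\in P}(y_i-y_j)$. We claim that
\begin{equation}\label{eq-match}
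\Psi_{m,k}(E)=\min_Pu(\Pi_P).
\end{equation}
A pair $(i,j)$ contributes at most $r+u(y_i-y_j)$ to $v_{E,\xi,r}(f_m)$. Each of the $2k-d$ unpaired roots contributes at most $r$. This gives the inequality $\le$.

Conversely, consider the balls $\{u(y-\xi)\ge r\}$ containing more than $k$ roots. They are nested since $2k>d$. There is a smallest one, with $0\le r<\infty$, since no root has multiplicity above $k$. The barycentre of the $n>k$ roots in this ball lies in the ball. It also lies in the henselization of $\mer$, by uniqueness of the ball. So we may take $\xi\in\mer$.

The $n$ roots fall into classes under the relation $u(y_i-y_j)>r$, each of size at most $k$. Since also $n-k\le n/2$, we can form $n-k$ disjoint pairs, each joining two different classes. There remain $2k-n\ge d-n$ roots in the ball, and we pair each of the $d-n$ outer roots with one of them. The resulting collection has $u(\Pi_P)=v_{E,\xi,r}(f_m)-kr$. This proves \eqref{eq-match}, and shows that some $\Pi_P$ is non-zero.

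Write $\prod_P(Z-\Pi_P)=Z^N+h_1Z^{N-1}+\dots+h_N$. The $h_j$ are symmetric in the roots, hence holomorphic on $S$, and $\min_Pu(\Pi_P)=\min_ju(h_j)/j$. We take the ideal generated by the $h_j^{N!/j}$.
\end{proof}

\begin{proposition}\label{prop-tame}
The functions $\psi_t$, $0.9\le t\le1$, form a tame family. Furthermore, $\psi_{0.7}$ is finite.
\end{proposition}
\begin{proof}
By \eqref{eq-disc},
$$\psi_{(k+1)/m}-A/m\le\Psi_{m,k}/m\le\psi_{(k-1)/m}+A/m.$$
Taking $m=10$ and $k=6$, we get $\psi_{0.7}\le CA$ for some $C$. As a function of $t$, the number $\psi_t(E)$ is non-negative, non-increasing and convex. So it is Lipschitz on $[0.8,\infty)$ with constant $10CA(E)$. Taking $k=\lceil mt\rceil$, we get $|\psi_t-\Psi_{m,k}/m|\le(1+20C)A/m$ for large $m$.
\end{proof}

\section{Heavy chains}
We call an irreducible curve $C$ on a model {\em heavy} if $\nu(T',C)>0.9$.

A disc $w=v_{E,\xi,k}$ of integer depth is the order along a surface birational to $E\times\C$. Its fibre coordinate is $z=(y-\xi)/x^k$, where $\ord_Ex=1$. Let $C$ be a curve on this surface that projects onto $E$ with degree $\ell(C)$. Its {\em increment} is
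$$\sigma(C)=\lim(\ord_Cf_m-w(f_m))/m.$$
If $C$ appears on a model and meets the fibre over $p$, then $\sigma(C)=\nu(T',C)$ by \eqref{eq-strict}. The restriction of $f_m/x^{w(f_m)}$ to the surface is a non-zero polynomial in $z$ of degree at most $m$. Therefore
\begin{equation}\label{eq-mass}
\sum_C\ell(C)\sigma(C)\le1.
\end{equation}
So at most one of these curves has increment above $0.9$, and it has degree one. The valuations $\ord_C$ with $\ell(C)=1$ are precisely the discs of depth $k+1$ that have a common centre with $w$.

Start from the disc $w^0$ of depth $0$, and follow the curves with increment above $0.9$. We get the {\em heavy chain} $w^0,w^1,\dots,w^n$ over $E$. It is finite because $\psi_{0.7}(E)<\infty$. By concavity, its increments $\sigma^j=\phi(w^{j+1})-\phi(w^j)$ satisfy
$$\nu(T,p)\ge\sigma^0\ge\dots\ge\sigma^{n-1}>0.9.$$
We set $\sigma^{-1}=1$ and $\sigma^n=0.9$.

\begin{definition}
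The {\em lag} at time $t$ of a disc $v$ of depth $r$ over $E$ is $e_t(v)=\psi_t(E)+tr-\phi(v)\ge0$.
\end{definition}

\begin{lemma}\label{lem-lag}
If $\sigma^{k-1}\ge t\ge\sigma^k$ then $e_t(w^k)\le0.09$.
\end{lemma}
\begin{proof}
The maximum $M$ of $\phi(w^j)-tj$ is attained at $j=k$. Fix $\xi$ and put $g(r)=\phi(v_{E,\xi,r})$. At integer depths the discs $v_{E,\xi,r}$ follow the heavy chain for a while. The next increment, and by concavity all later ones, are at most $0.9\le t$. Thus $g(j)-tj\le M$ for all integers $j\ge0$. For $r=j+\theta$ with $0\le\theta\le1$ we have $g(r)\le\min(g(j)+\theta,g(j+1))$. Hence
$$g(r)-tr\le M+\min\big((1-t)\theta,\,t(1-\theta)\big)\le M+t(1-t)\le M+0.09.\qedhere$$
\end{proof}

\section{Charts}
Let $(B,\Delta)$ be a frame on which all $\psi_t$, $0.9\le t\le1$, have excess at most $\delta=0.001$. Let $b\in B$ be a point over $o$. We now denote by $x_1,x_2\in\mer$ local coordinates at $b$ in which the components of $\Delta$ through $b$ are $E_1=\{x_1=0\}$ and, possibly, $E_2=\{x_2=0\}$. If $E_2$ is absent, then $k_2=0$ below and the terms with index $2$ are omitted.

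A {\em chart} at $b$ is an open subset of a model with coordinates $(x_1,x_2,z)$ that contains the whole line $F=\{x_1=x_2=0\}\cong\C$ and in which
$$y=\xi+x_1^{k_1}x_2^{k_2}z.$$
Here $k_i\ge0$ are integers, and $\xi\in\mer$ is regular at $b$. The plane $\{x_i=0\}$ represents the disc $w_i=v_{E_i,\xi,k_i}$. Fix $t\in[0.9,1]$ and write $e_i=e_t(w_i)$.

\begin{lemma}\label{lem-chart}
The following estimates hold in a chart.
\begin{enumerate}
\item[(a)] $\nu(T',F)\le e_1+e_2+\delta$, and $\nu(T',a)\le t+e_1+e_2+\delta$ for $a\in F$.
\item[(b)] $\nu(T',a)+\nu(T',a')\le1+2\nu(T',F)$ for distinct $a,a'\in F$.
\item[(c)] Blow up the curve $\{x_1=z=0\}$, obtaining a disc $w'$ over $E_1$. One point over the origin lies outside the new chart $(x_1,x_2,z/x_1)$. Its Lelong number is at most $e_1+e_2+e_t(w')+2\delta$.
\item[(d)] Blow up a point $a\in F$, obtaining a disc $w'$ over $E_b$. Then $e_t(w')\le t+e_1+e_2+\delta-\nu(T',a)$. The point over $a$ in the direction of $F$ has Lelong number at most $e_1+e_2+e_t(w')+\delta$. The other points over $a$ lie in charts at the points of $E_b$.
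\end{enumerate}
\end{lemma}
\begin{proof}
Translating $z$, we may assume that $a$ is the origin. Let $b'$ be the intersection of $E_b$ with the strict transform of $E_1$. The orders along $F$, at $a$, and at the points singled out in (c) and (d) are, respectively,
$$v_{E_b,\xi,k_1+k_2},\quad v_{E_b,\xi,k_1+k_2+1},\quad v_{E_{b'},\xi,2k_1+k_2+1},\quad 2v_{E_b,\xi,k_1+k_2+1/2}.$$
On these discs we use $\phi(v_{E,\xi,r})\le\psi_t(E)+tr$, together with
\begin{align*}
\psi_t(E_b)&\le\psi_t(E_1)+\psi_t(E_2)+\delta,\\
\psi_t(E_{b'})&\le2\psi_t(E_1)+\psi_t(E_2)+2\delta.
\end{align*}
According to \eqref{eq-strict}, we have to subtract $\phi(w_i)=\psi_t(E_i)+tk_i-e_i$, and in the last two cases also $\phi(w')$. (If $w_i$ is not exceptional, then $k_i=0$ and $\phi(w_i)=0$.) The depth of $w'$ is $k_1+1$ in (c) and $k_1+k_2+1$ in (d). This gives (a), (c) and (d).

For (b), note that the strict transform of $f_m$ is a polynomial in $z$ of degree at most $m$. Let $l$ be its order along $F$, and let $h(z)\ne0$ be the coefficient of a monomial of degree $l$ in $x_1,x_2$. The multiplicity of the strict transform at $a$ is at most $l+\ord_ah$, and $\ord_ah+\ord_{a'}h\le m$. Divide by $m$ and let $m\to\infty$.
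\end{proof}

\section{One round of blow-ups}
Since $\nu(T,Z)\le1/2$ for surfaces, each model has locally finitely many heavy curves. A {\em greedy sequence} blows up at each step a heavy curve with the largest Lelong number, ties being broken arbitrarily.

\begin{proposition}\label{prop-local}
There is a sequence of blow-ups with centres over $p$, called the {\em preparation}, with the following property. Any subsequent greedy sequence has centres that are smooth along the fibre over $p$, and after finitely many steps affecting this fibre no heavy curve meets it. After finitely many further blow-ups of points over $p$, the Lelong numbers on the fibre are less than $0.995$, and the exceptional divisor has normal crossings along it.
\end{proposition}
\begin{proof}
We may assume that $\nu(T,p)>0.9$, as otherwise there is nothing to do. The heavy curves through $p$ lie in $\{f_m=0\}$ for large $m$, so they project to a curve $\Gamma\subset S$, possibly empty. By Propositions \ref{prop-plane} and \ref{prop-tame}, there is a frame $(B,\Delta)$ with excess at most $\delta=0.001$. We choose it so that $\Delta$ contains the strict transform of $\Gamma$ and has pairwise disjoint non-exceptional components.

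{\em Preparation.} Blow up $p$, and let $q$ be the point in the direction of the $y$-axis. The strict transforms of the $f_m$ do not vanish at $q$, so $\nu(T',q)=0$. By Corollary \ref{cor-double}, the Lelong numbers over $q$ vanish on all later models. In particular, no heavy curve passes over $q$.

Near the rest of the exceptional plane, the model coincides with a line bundle over the blow-up $B_1$ of $o$. For each point blown up in $B\to B_1$, we blow up the closure of the line over it. This closure is a compact curve, and its additional points lie over $q$. We first blow up points over $q$ to make it smooth and to give it normal crossings with the exceptional divisor. Away from $q$, the effect is to pull the line bundle back to $B$.

Every point over $p$ that is not over $q$ now lies in a chart at some $b\in B$, with $\xi=0$ and $k_i=\ord_{E_i}\mathfrak m_o$. By \eqref{eq-weier}, we have $\phi(v_{E_i,0,r})=\nu(T,p)r$ for $r\le k_i$. Thus $w_i$ is the member $w_i^{k_i}$ of the heavy chain over $E_i$, and all earlier increments of this chain are equal to $\nu(T,p)$.

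{\em The greedy sequence.} Fix $b$. We show by induction that at every step the following conditions hold.
\begin{enumerate}
\item[(i)] There is a chart at $b$ with $w_i=w_i^{k_i}$.
\item[(ii)] The points over $b$ outside this chart have Lelong numbers at most $0.9$.
\item[(iii)] $\min_i\sigma_i^{k_i-1}\ge\max_i\sigma_i^{k_i}$.
\end{enumerate}
They hold after the preparation. Suppose that they hold at some step, and take $t=\max_i\sigma_i^{k_i}$. Lemma \ref{lem-lag} gives $e_i\le0.09$. So $\nu(T',F)\le0.181$ by Lemma \ref{lem-chart}(a), and $F$ is not heavy.

Consider a heavy curve passing over $b$. By (ii), it passes over $b$ only inside the chart. It lies over $p$ or over a heavy curve of $X$, so it projects onto some $E_i$. By \eqref{eq-mass}, it has degree one over $E_i$, and it is the curve $C_i$ that defines $w_i^{k_i+1}$. Hence near $F$ it is a smooth section $\{x_i=0,\ z=c\}$. The function $c$ on $E_i$ is regular at $b$, and it is rational if $E_i$ is exceptional. So it extends to an element of $\mer$ regular at $b$.

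Conversely, if $w_i^{k_i}$ is not the last disc of its chain, then the curve $C_i$ is heavy and passes over $b$. Indeed, it avoids the points over $q$, and it is either compact or lies over a curve through $p$. Note that $C_1$ and $C_2$ are not branches of the same curve, since at least one of $E_1,E_2$ is exceptional.

Suppose that the greedy sequence blows up $C_1$. Then $\sigma_1^{k_1}=t$. Changing $\xi$, we may assume that $C_1=\{x_1=z=0\}$. The Lelong number at the origin exceeds $0.9$. By Lemma \ref{lem-chart}(b), at the other points of $F$ it is at most $1+0.362-0.9<0.9$. Lemma \ref{lem-lag} also gives $e_t(w_1^{k_1+1})\le0.09$. So the point in Lemma \ref{lem-chart}(c) has Lelong number at most $0.272$. Thus the chart $(x_1,x_2,z/x_1)$ satisfies (i) and (ii). Condition (iii) is preserved because the increments of each chain decrease.

Each step advances along one of finitely many finite chains. So the sequence ends, and then every $w_i$ is the last disc of its chain. The preimage of $\Delta$ has normal crossings at every step, hence so does the exceptional divisor.

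{\em The last points.} Take $t=0.9$. By Lemma \ref{lem-lag}, all lags $e_i$ are now at most $0.09$. Call a point {\em high} if its Lelong number is at least $0.995$. By (ii), a high point lies in a chart. Since $0.9+0.09+\delta<0.995$, Lemma \ref{lem-chart}(a) shows that it lies over a double point of $\Delta$. It also shows that no line $F$ consists of high points. So there are finitely many high points over $p$.

Blow up one of them. By Lemma \ref{lem-chart}(d), the new disc has lag
$$e_t(w')\le e_1+e_2-0.094\le\min(e_1,e_2)-0.004,$$
and the point in the direction of $F$ is not high. The other new points lie in charts over a refinement of the frame, with lags at most $0.09$, so the same argument applies to them. At each new high point the sum of the two lags has dropped by at least $0.004$. Lags are non-negative, so the process ends. Blow-ups of points preserve normal crossings.
\end{proof}

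\begin{theorem}\label{thm-round}
Suppose that $\nu(T,x)\le\mu$ for $x\in K$, where $\mu>0$, and that $\nu(T,Z)\le\mu/2$ for all surfaces $Z$ meeting $K$. Then there is a model whose exceptional divisor has normal crossings and on which all Lelong numbers of $T'$ are less than $0.995\mu$.
\end{theorem}
\begin{proof}
We may assume that $\mu=1$. For $p\in K$, carry out Proposition \ref{prop-local} with some greedy sequence. Its conclusions are open conditions, so they hold over a neighbourhood $U_p$ of $p$. We choose $U_p$ so small that, at every step, all heavy curves over $U_p$ meet the fibre over $p$.

Over a point $x\in U_p\setminus\{p\}$ only heavy curves are blown up. At each step at most one of them passes over $x$, as they lie over distinct branches of $\Gamma$. Therefore the outcome near $x$ is the same for all greedy sequences, and it does not depend on the preparation at $p$.

Cover $K$ by finitely many sets $U_{p_j}$, and perform the preparation over each $p_j$. Then run one greedy sequence on the whole model, and finally blow up the last points over each $p_j$. Over $p_j$ the result is described by Proposition \ref{prop-local}, and over any other point of $K$ by the previous paragraph. In particular, all centres are smooth and the sequence is finite.
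\end{proof}

\ \\

\noindent{\bf\Large Part III. Normal crossings.}
\section{Embedded resolution in the presence of a current}
When Theorem \ref{thm-round} is iterated, the exceptional divisors of different rounds need not have normal crossings with each other. The next theorem repairs this. Its constant depends only on the multiplicity of the surface to be resolved.

\begin{theorem}\label{thm-snc}
Let $D\subset X$ be a reduced surface with multiplicities at most $n$ on $K$. Suppose that $\nu(T,x)\le\mu$ on $K$, where $\mu>0$. Then there is a model on which the preimage of $D$ contains the exceptional locus and has simple normal crossings, and on which the Lelong numbers of $T'$ are at most $10^{4n}\mu$.
\end{theorem}
\begin{proof}
We recall the standard scheme, see \cite{BM,Wl} and \cite[Chapter 3]{Ko}. Let $D'$ be the strict transform of $D$. We treat the multiplicities $d=n,n-1,\dots,1$ in turn. When the turn of $d$ comes, the existing exceptional divisors are called {\em old}, and those created afterwards {\em new}. For $s=3,2,1,0$ in turn, except for $(d,s)=(1,0)$, let $\Sigma$ be the set of points where $D'$ has multiplicity $d$ and which lie on $s$ old divisors. A {\em stage} consists in making $\Sigma$ empty by blow-ups whose centres lie in $\Sigma$ and have normal crossings with the new divisors. Such centres have normal crossings with the whole exceptional divisor, since they lie in all the old divisors that they meet.

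Near a point of multiplicity $d$ there is a smooth {\em surface of maximal contact} $H$. When the turn of $d$ comes, it is given by a derivative of order $d-1$ of an equation of $D'$. Its strict transforms contain all points of multiplicity $d$ and have normal crossings with the new divisors.

At the start of a stage, take any coordinates at $p\in\Sigma$ with $H=\{y=0\}$. Let $\sum\gamma_j(x)y^j$ be an equation of $D'$, and let $h_1,\dots,h_s$ be equations of the old divisors through $p$. Put $N=d!$, and consider the ideal
$$\ic=\big(\gamma_j^{N/(d-j)},\ j<d;\quad h_l(x,0)^N,\ 1\le l\le s\big)$$
on $H$. Near $p$ we have $\Sigma=\{x\in H:\ \ord_x\ic\ge N\}$. This description persists during the stage, provided that at each blow-up we divide $\ic$ by the $N$-th power of the exceptional equation. The ideal $\ic$ is non-zero, because $D$ is reduced and $(d,s)\ne(1,0)$.

After the last stage $D'$ is smooth, is disjoint from the old divisors, and has normal crossings with the new ones. There are fewer than $4n$ stages, so it remains to prove the lemma below.
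\end{proof}

\begin{lemma}\label{lem-stage}
If the Lelong numbers are at most $\mu$ at the start of a stage, then the stage can be carried out so that they are less than $10\mu$ at its end.
\end{lemma}
\begin{proof}
We denote the model and the current at the start of the stage by $X$ and $T$. First we work near $p\in\Sigma$. Use the coordinates of Section \ref{sec-discs}, with $S=H=\{y=0\}$. Put $a(E)=\ord_E(\ic)/N$ and $\phi_E(r)=\phi(v_{E,0,r})$. For $0\le t\le\mu$ define
$$\chi_t(E)=\sup_{0\le r\le a(E)}(\phi_E(r)-tr).$$

This is a tame family. Indeed, it is Lipschitz in $t$ with constant $a(E)\le CA(E)$. Write $f_m=\sum g_jy^j$, $u=\ord_E$ and $k=\lfloor mt\rfloor$. The maximum of $\min_j(u(g_j)+(j-k)r)$ over $0\le r\le a(E)$ equals the minimum of the numbers
$$u(g_j)+\max(j-k,0)\,a(E)\quad\text{and}\quad\frac{(j-k)u(g_i)+(k-i)u(g_j)}{j-i},\ \ i<k<j.$$
So it is a positive multiple of the order of a non-zero ideal. By \eqref{eq-disc}, after division by $m$ it differs from $\chi_t(E)$ by at most $(A(E)+2a(E))/m$.

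Take a frame $(B,\Delta)$ on which all $\chi_t$ have excess at most $\mu/2$. We arrange that $\ic$ defines a divisor supported in $\Delta$, that $\Delta$ contains the traces of the new divisors on $H$, and that its non-exceptional components are disjoint. As the preparation, we perform in the threefold those point blow-ups of $B\to H$ whose centres belong to the current set $\Sigma$. The Lelong numbers remain at most $\mu$. Near $\Sigma$, the strict transform $H'$ of $H$ now coincides with $B$.

At a point $b\in\Sigma$ over $p$ we have coordinates with $y=x_1^{k_1}x_2^{k_2}z$ and $H'=\{z=0\}$. As before, $E_i=\{x_i=0\}\subset H'$ are the components of $\Delta$ through $b$, and the terms with index $2$ are omitted if there is only one. Put $a_i=a(E_i)$ and $\phi_i=\phi_{E_i}$. The transform of $\ic$ is generated by the monomial with exponents $N(a_i-k_i)\ge0$. Thus $E_i\subset\Sigma$ if and only if $k_i+1\le a_i$. In this case $E_i$ is an allowed centre, and its blow-up replaces $k_i$ by $k_i+1$ without changing $H'$. Writing $k=k_1+k_2$, we get from \eqref{eq-strict}
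\begin{align*}
\nu(T',E_i)&=\phi_i(k_i+1)-\phi_i(k_i),\\
\nu(T',b)&=\phi_{E_b}(k+1)-\phi_1(k_1)-\phi_2(k_2).
\end{align*}

We blow up the curves of $\Sigma$ as long as there are any, always choosing one with the largest Lelong number. Consider the list of all increments $\phi_i(j+1)-\phi_i(j)$, for $i=1,2$ and integers $0\le j\le a_i-1$, followed by zeros. Let $M(k)$ be the sum of the $k$ largest entries, and put
$$\Theta=M(k)-\phi_1(k_1)-\phi_2(k_2).$$
By concavity, $M(k)=\phi_1(j_1)+\phi_2(j_2)$ for some $j_1+j_2\le k$. This is at most $\phi_{E_b}(k)$, since $\ord_{E_b}\ge\ord_{E_1}+\ord_{E_2}$ on holomorphic functions. So right after the preparation we have $\Theta\le\nu(T',b)\le\mu$. Each blow-up through $b$ uses the largest increment not yet used, which is at least $M(k+1)-M(k)$. Therefore $\Theta\le\mu$ at every step.

Now take $t=M(k+1)-M(k)\in[0,\mu]$. The sum of the maxima of $\phi_i(j)-tj$ over the integers $0\le j\le a_i$ is $M(k)-tk$. Rounding the depths down, we get
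$$\chi_t(E_1)+\chi_t(E_2)\le M(k)-tk+2\mu.$$
Since $k\le a_1+a_2=a(E_b)$, it follows that
$$\phi_{E_b}(k)\le\chi_t(E_b)+tk\le M(k)+2.5\mu.$$
Hence $\nu(T',b)\le\Theta+3.5\mu\le4.5\mu$ at every step. By Corollary \ref{cor-double}, the other points created over $b$ have Lelong numbers at most $9\mu$. They are not on $H'$, so they are not touched again in this stage.

When no curves are left, $\Sigma$ consists of double points of $\Delta$ at which the numbers $\alpha_i=a_i-k_i$ satisfy $\alpha_i<1$ and $\alpha_1+\alpha_2\ge1$. The blow-up of such a point creates a curve with the number $\alpha_1+\alpha_2-1<\min(\alpha_1,\alpha_2)$. These numbers lie in $\frac1N\Z_{\ge0}$, so finitely many point blow-ups make $\Sigma$ empty over $p$. They do not increase the Lelong numbers.

The local constructions are combined as in the proof of Theorem \ref{thm-round}. Over a point $x\ne p$ close to $p$, only curves of $\Sigma$ are blown up, and at most one of them passes over $x$ at each step. So the outcome near $x$ depends neither on the order nor on the preparation. It has empty $\Sigma$ and, by semicontinuity, Lelong numbers less than $10\mu$. We cover $\Sigma\cap K$ by finitely many such neighbourhoods and prepare over their base points. Then we blow up the curves of $\Sigma$ globally in the above order, and finish with the remaining points. Outside $\Sigma$ nothing changes.
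\end{proof}

\section{The desingularization theorem}
\begin{theorem}\label{thm-main}
Let $T$ be a closed positive $(1,1)$-current on a complex manifold $X$ of dimension three. Let $K\subset X$ be compact, and let $\varepsilon>0$. After shrinking $X$ around $K$, there is a finite composition $\pi:Y\to X$ of blow-ups of points and smooth curves such that
$$\pi^*T=[D]+R.$$
Here $D$ is an effective $\R$-divisor whose support, together with the exceptional divisor, has simple normal crossings, and $R$ is a closed positive current with $\nu(R,y)<\varepsilon$ for all $y\in Y$.
\end{theorem}
For compact $X$ we take $K=X$, and no shrinking is needed.
\begin{proof}
Put $\theta=10^{-4001}\varepsilon$. By Siu's theorem we can write $T=[D_0]+R_0$, where $D_0$ is an effective $\R$-divisor with finitely many components and $\nu(R_0,Z)\le\theta$ for all surfaces $Z$. On any model, let $R$ be the strict transform of $R_0$. Let $G$ be the reduced union of the exceptional divisor and the strict transform of $D_0$. Then $\pi^*T-R$ is an effective $\R$-divisor supported in $G$, and $\nu(R,Z)\le\theta$ for all surfaces $Z$.

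We say that a model has {\em level} $\mu$ if all Lelong numbers of the current
$$R+0.001\mu[G]$$
are at most $\mu$. Start from a model on which $G$ has normal crossings. Since $G$ has multiplicities at most $3$, this model has level $\mu$ for all large $\mu$.

Suppose that a model has level $\mu\ge4\theta$. Then the current $R+0.001\mu[G]$ satisfies the hypotheses of Theorem \ref{thm-round}. On the resulting model, its strict transform has Lelong numbers less than $0.995\mu$. The new exceptional divisor has multiplicities at most $3$, so adding it to $G$ raises these numbers by at most $0.003\mu$. Thus the new model has level $0.998\mu$.

After finitely many rounds we reach a level $\mu<4\theta$. On this model the Lelong numbers of $R$ are less than $4\theta$, and the multiplicities of $G$ are at most $1000$. Theorem \ref{thm-snc} now gives $G$ simple normal crossings, while the Lelong numbers of $R$ stay below $10^{4000}\cdot4\theta<\varepsilon$. By Siu's theorem this bound extends from the preimage of $K$ to the preimage of a neighbourhood of $K$.
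\end{proof}

\begin{remark}
The proof uses only the Lelong numbers of local potentials and of their pull-backs. These do not change when a smooth function is added. So the theorem also applies to quasi-plurisubharmonic functions. The pull-back of such a function is the sum of a function with logarithmic poles along $D$ and a quasi-plurisubharmonic function with Lelong numbers less than $\varepsilon$.
\end{remark}

\begin{remark}\label{rem-higher}
Dimension three is used in two ways. First, the base of the projection is a surface. There further blow-ups do not increase the excess, and this is what makes Proposition \ref{prop-plane} uniform in $t$. Second, the only blow-ups that depend on the projection lie over finitely many points, so the local constructions fit together. For $n\ge4$ both arguments fail as they stand, and we do not know whether \eqref{eq-main} can be achieved.
\end{remark}

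\end{document}
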